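\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\def\cA{\mathscr{A}}
\def\cF{\mathscr{F}}
\def\cI{\mathscr{I}}
\def\cK{\mathscr{K}}
\def\cM{\mathscr{M}}
\def\cO{\mathscr{O}}
\def\cR{\mathscr{R}}
\def\cU{\mathscr{U}}
\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\oX{\overline X}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[lemm]{Remark}

\title[Complete subvarieties through a general point]{Complete subvarieties through a general point of the moduli space of polarized K3 surfaces and hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

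\begin{document}

\begin{abstract}
We prove that, in every large degree, any finite set of general points of the moduli space of smooth polarized K3 surfaces lies on a complete subvariety of dimension~$6$, and on one of dimension~$7$ for almost all degrees. In particular, there are complete families of these dimensions whose very general member has Picard number one. We prove a similar result for every deformation type of hyper-K\"ahler manifolds with $b_2\ge7$. For the generalized Kummer type and almost all degrees, we determine the maximal dimension of a complete subvariety.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Denote by $\cF^0_{2e}$ the moduli space of smooth complex K3 surfaces with a primitive ample class of degree $2e$. It is the complement of a divisor, the discriminant, in a $19$-dimensional orthogonal modular variety $\cF_{2e}$. General linear sections of the Baily--Borel compactification give complete subvarieties of $\cF_{2e}$ of all dimensions up to $17$, which is the maximum (\cite{gk}), but those of positive dimension meet the discriminant. In fact, Borcherds, Katzarkov, Pantev, and Shepherd-Barron showed that $\cF^0_2$ is affine. They also found a complete curve in $\cF^0_{28}$ (\cite{bkps}), and Debarre and Macr\`i found complete curves in $\cF^0_{2e}$ for all $e\ge 62$ (\cite[Theorem~1.1]{dm}). These constructions start from abelian surfaces, so the K3 surfaces that they produce have Picard number at least $17$.

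We show that, in large degree, complete families exist through a general point, and that their dimension can be much larger than one. Let us say that an irreducible variety $\cM$ \emph{has property $(C_d)$} if there is a dense Zariski open subset $\cU\subset\cM$ such that every finite subset of $\cU$ is contained in an irreducible complete subvariety of $\cM$ of dimension $d$.

\begin{theo}\label{main}
\textnormal{(a)} For all sufficiently large $e$, the moduli space $\cF^0_{2e}$ has property~$(C_6)$.

\textnormal{(b)} Let $N\ge2$ be an integer. For all sufficiently large $e$ that are not the square of a unit modulo $N$, it has property $(C_7)$. In particular, it has property $(C_7)$ for all large $e\not\equiv1\pmod{24}$, and for all $e$ outside a set of density zero.
\end{theo}

One can prescribe a point of Picard number one, and the very general member of the resulting complete family then has Picard number one. By \cite[Theorem~1.1]{bkps}, this cannot hold for all members. The open set $\cU$ cannot be the whole moduli space (Remark~\ref{rem}). We have not estimated how large $e$ must be, and we do not know whether $7$ is optimal.

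Debarre and Macr\`i also obtain complete curves of polarized hyper-K\"ahler manifolds of $\mathrm{K3}^{[k]}$-type and $\Kum_k$-type, by forming relative moduli spaces over their families of surfaces. These curves again lie in the Noether--Lefschetz locus. Our method uses only periods and does not depend on the deformation type. In the next two statements, $\cM$ is any connected component of the moduli space of hyper-K\"ahler manifolds of the given type with a primitive ample class, and the \emph{degree} is the Beauville--Bogomolov--Fujiki square of that class.

\begin{theo}\label{thm:HK}
Fix a deformation type of hyper-K\"ahler manifolds with second Betti number $b\ge7$. In all sufficiently large degrees, $\cM$ has property $(C_d)$ with
\[
d=\max\Bigl\{1,\Bigl\lfloor\frac{b-9}2\Bigr\rfloor\Bigr\}.
\]
If $b\ge10$ is even, it has property $(C_{b/2-4})$ in all degrees outside a set of density zero.
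\end{theo}

This covers all known deformation types. It gives dimension $7$ in all large degrees for the types $\mathrm{K3}^{[k]}$ ($k\ge2$) and OG10, and dimension $8$ in almost all degrees for OG10. For the generalized Kummer type, the method gives a sharp result.

\begin{theo}\label{thm:Kum}
Fix $k\ge2$ and consider manifolds of $\Kum_k$-type. In all degrees outside a set of density zero, $\cM$ has property $(C_2)$. In no degree does it contain a complete subvariety of dimension greater than $2$.
\end{theo}

Let us explain the idea for K3 surfaces. Let $\Lambda$ be the primitive cohomology lattice. The discriminant is given by the hyperplanes $\delta^\perp$, for $\delta\in\Lambda$ with $\delta^2=-2$. If $x\in\Lambda^\vee$ satisfies $-\frac12<x^2<0$ and if $x^\perp$ meets $\delta^\perp$ in the period domain, the integer $(x,\delta)$ vanishes by the Cauchy--Schwarz inequality. By imposing congruence conditions on $x$, we get ten divisors on a finite cover of $\cF_{2e}$ whose common intersection misses the discriminant. The main point (Proposition~\ref{prop:big}) is that each of these divisors is \emph{big} when $e$ is large. Their intersection can then be moved through a general point while remaining disjoint from the discriminant. Two more equations remove the cusps, which leaves dimension $19-10-2=7$. In case (a), we need eleven divisors.

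This bigness contrasts with the results of Barros, Flapan, and Zuffetti (\cite{bfz}) on the extremality of individual Heegner divisors. We prove it by a volume estimate. The Poincar\'e series with poles along a hyperplane arrangement that we use are those of Looijenga (\cite[Section~7]{loo}; see also \cite{ww}). The arithmetic inputs are Siegel's mean value formula and Ekedahl's sieve.

\section{Big divisors on orthogonal modular varieties}\label{sec:big}

Let $\Lambda$ be an even lattice of signature $(2,n)$, with $n\ge4$. We set $r\coloneqq n+2$ and $D\coloneqq|\Lambda^\vee/\Lambda|$. We say that $\Lambda$ is \emph{$\kappa$-cyclic} if $\Lambda^\vee/\Lambda$ has a cyclic subgroup of index at most $\kappa$.

Let $\Omega$ be one of the two components of $\{[z]\in\P(\Lambda_\C)\mid z^2=0,\ (z,\bar z)>0\}$, which we identify with the space of positive planes in $\Lambda_\R$, and let $O^+(\Lambda)$ be the group of isometries of $\Lambda$ that preserve it. For $x\in\Lambda_\Q$ with $x^2<0$, we set $\Omega_x\coloneqq\Omega\cap x^\perp$.

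Let $\Gamma\subset O^+(\Lambda)$ be a neat subgroup of finite index and set $X\coloneqq\Gamma\backslash\Omega$. The Baily--Borel compactification $\oX$ is normal and projective, and the tautological line bundle extends to an ample $\Q$-line bundle $\lambda$ on $\oX$ (\cite{bb}). The boundary $\partial X$ has dimension at most $1$, and its strata correspond to the $\Gamma$-orbits of nonzero isotropic subspaces of $\Lambda_\Q$. A $\Gamma$-invariant meromorphic function on the cone over $\Omega$, homogeneous of degree $-k$, defines a rational section of $\lambda^{k}$, by Levi's extension theorem and GAGA.

Fix an integer $N\ge3$ and a real number $0<\eps\le1$, and assume that $\Gamma$ acts trivially on $\Lambda^\vee/N\Lambda^\vee$. For a primitive vector $v\in\Lambda^\vee$, the set
\[
\cA_v\coloneqq\{x\in v+N\Lambda^\vee\mid -\eps<x^2<0\}
\]
is a finite union of $\Gamma$-orbits. Let $W_v\subset\oX$ be the closure of the image of $\bigcup_{x\in\cA_v}\Omega_x$, viewed as a reduced Weil divisor. This section is devoted to the following result.

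\begin{prop}\label{prop:big}
There is a constant $D_0=D_0(n,\kappa,N,\eps)$ with the following property. If $\Lambda$ is $\kappa$-cyclic and $D\ge D_0$, then for all $\Gamma$ and $v$ as above, some negative power of $\lambda$ has a nonzero rational section that is regular on $\oX\smallsetminus W_v$.
\end{prop}

From now on, $\Lambda$ is $\kappa$-cyclic. The constants implied by $\ll$ and $\gg$, and the meaning of ``$D$ is large'', depend only on $n,\kappa,N,\eps$. We will show that, relative to the volume of $X$, the divisor $W_v$ has degree $\ll D^{1/2}$ and has $\gg D^{n/2}$ normal crossing points of multiplicity $n$. These two estimates will imply the proposition.

\subsection{A mean value estimate}

Let $\omega$ be the invariant K\"ahler form on $\Omega$ that represents $c_1(\lambda)$. For a function $f$ on $X$, we write $\langle f\rangle\coloneqq\int_Xf\omega^n/\int_X\omega^n$. For $z\in\Omega$ and $x\in\Lambda_\R$, let $x_z$ be the orthogonal projection of $x$ to the positive plane $z$. The formula
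\[
\|x\|_z^2\coloneqq 2x_z^2-x^2
\]
defines a Euclidean norm, for which $\Lambda$ has covolume $D^{1/2}$ and $\Lambda^\vee$ is isometric to the Euclidean dual of $\Lambda$. For $y>0$, set
\[
\theta_y(z)\coloneqq\sum_{u\in\Lambda}\exp(-\pi y\|u\|_z^2).
\]

\begin{lemm}\label{lem:siegel}
There is a constant $C=C(n,\kappa)$ such that $\langle\theta_y\rangle\le1+CD^{-1/2}y^{-r/2}$ for all $0<y\le1$.
\end{lemm}

\begin{proof}
Since $r>4$, Siegel's mean value formula for indefinite theta series (\cite{sie}; see also \cite[Section~2.3]{adkly}) applies. It reads
\[
\langle\theta_y\rangle=1+\sum_{\substack{c\ge1,\ d\in\Z\\ \gcd(c,d)=1}}\frac{\zeta\,D^{-1/2}c^{-r/2}S(c,d)}{(d+icy)(d-icy)^{n/2}},
\]
where $\zeta$ is an eighth root of unity and $S(c,d)\coloneqq\sum_{u\in\Lambda/c\Lambda}\exp(-\pi i d\,u^2/c)$. Expanding $|S(c,d)|^2$ and using the orthogonality of characters, we get
\[
|S(c,d)|^2\le c^r\,|(\Lambda\cap c\Lambda^\vee)/c\Lambda|\le\kappa c^{r+1},
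\]
because $(\Lambda\cap c\Lambda^\vee)/c\Lambda$ is isomorphic to the $c$-torsion subgroup of $\Lambda^\vee/\Lambda$. The only term with $d=0$ has $c=1$, hence
\[
\langle\theta_y\rangle-1\le\Bigl(\frac\kappa D\Bigr)^{1/2}\Bigl(y^{-r/2}+\sum_{c\ge1,\ d\ne0}c^{1/2}\max(cy,|d|)^{-r/2}\Bigr).
\]
As $r\ge6$, we have $\max(cy,|d|)^{-r/2}\le(cy)^{-7/4}|d|^{-5/4}$. The last sum is therefore $\ll y^{-7/4}\le y^{-r/2}$.
\end{proof}

Let $B_z\subset\Omega$ be the ball of center $z$ and radius $1$, and let $\beta\coloneqq\int_{B_z}\omega^n$, which depends only on $n$. If $\mu$ is a $\Gamma$-invariant positive measure on $\Omega$ and $\mu(X)$ is the mass of the induced measure on $X$, Fubini's theorem gives
\begin{equation}\label{fubini}
\beta\,\mu(X)=\langle z\mapsto\mu(B_z)\rangle\int_X\omega^n.
\end{equation}
By Mumford's theorem (\cite{mum}), applied to $X$ and to the normalizations of the components of $W_v\cap X$, the intersection numbers on $\oX$ are given by
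\[
(\lambda^n)=\int_X\omega^n\qquad\textnormal{and}\qquad(\lambda^{n-1}\cdot W_v)=\int_{W_v\cap X}\omega^{n-1}.
\]

\begin{lemm}\label{lem:degree}
We have $(\lambda^{n-1}\cdot W_v)\ll D^{1/2}(\lambda^n)$.
\end{lemm}

\begin{proof}
Suppose that $x\in\cA_v$ and that $\Omega_x$ contains a point $z'\in B_z$. Then $\|x\|^2_{z'}=-x^2<1$, hence $\|x\|_z\ll1$. Moreover, $\Omega_x\cap B_z$ lies in a ball of radius $2$ of the totally geodesic submanifold $\Omega_x$, so its volume is $\ll1$. The volume of $B_z\cap\bigcup_{x\in\cA_v}\Omega_x$ is therefore
\[
\ll\sum_{x\in\Lambda^\vee}\exp(-\pi\|x\|_z^2)=D^{1/2}\theta_1(z),
\]
by Poisson summation. We conclude with \eqref{fubini} and Lemma~\ref{lem:siegel}.
\end{proof}

\begin{lemm}\label{lem:thick}
If $D$ is large, there is a subset of $X$ of at least half the total volume, above which one has $\|u\|_z\gg D^{1/(2r)}$ for all nonzero $u\in\Lambda$.
\end{lemm}

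\begin{proof}
Take $y\coloneqq(4C)^{2/r}D^{-1/r}$, which is at most $1$ for $D$ large. By Lemma~\ref{lem:siegel}, we have $\langle\theta_y-1\rangle\le\frac14$, so that $\theta_y-1\le\frac12$ on at least half of $X$. At such a point, every nonzero $u\in\Lambda$ satisfies $2\exp(-\pi y\|u\|_z^2)\le\frac12$, hence $\pi y\|u\|_z^2\ge1$.
\end{proof}

\subsection{Counting vertices}

We call a point $z\in\Omega$ a \emph{vertex} if exactly $n$ elements of $\cA_v$ are orthogonal to $z$, and if they are linearly independent. The image $V\subset X$ of the set of vertices is finite, since it consists of isolated points of the algebraic set where $W_v\cap X$ has multiplicity at least $n$.

An $n$-tuple of vectors in a lattice is \emph{primitive} if it is part of a basis, or equivalently, if it is linearly independent modulo every prime. We need to know that such tuples are abundant.

\begin{lemm}\label{lem:sieve}
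Let $B\subset(\R^r)^n$ be a product of $n$ open balls and let $\cK\subset\GL_r(\R)$ be compact. There are $c>0$ and $T_0$ such that, for all $T\ge T_0$, all $\gamma\in\cK$, and all primitive tuples $a\in(\Z^r)^n$, the set $T\gamma^{-1}B$ contains at least $cT^{rn}$ primitive tuples congruent to $a$ modulo $N$.
\end{lemm}

\begin{proof}
There are $\eta,R>0$ such that each $\gamma^{-1}B$ contains a translate of $[0,\eta]^{rn}$ and is contained in $[-R,R]^{rn}$. The proportion of tuples that are dependent modulo a prime $\ell$ is at most $\sum_{i=0}^{n-1}\ell^{i-r}\le2\ell^{-3}$, and $\sum_\ell2\ell^{-3}<\frac12$. A tuple congruent to $a$ modulo $N$ is independent modulo the primes that divide $N$. By the Chinese remainder theorem, for fixed $M$ and large $T$, the set $T\gamma^{-1}B$ therefore contains at least $\frac12(\eta T/N)^{rn}$ tuples that are congruent to $a$ modulo $N$ and independent modulo all primes $\ell<M$. This is uniform in $\gamma$ and $a$.

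Ekedahl's sieve (\cite{eke}, \cite[Lemma~5.1]{poo}) says that, given two coprime polynomials with integer coefficients, the upper density of the set of integral points where their values have a common prime factor $\ge M$ tends to $0$ as $M\to\infty$. Apply this to two distinct maximal minors of the generic $r\times n$ matrix. If we choose first $M$ and then $T$ large, at most $\frac14(\eta T/N)^{rn}$ tuples in $[-RT,RT]^{rn}$ are dependent modulo some prime $\ell\ge M$. The lemma follows.
\end{proof}

\begin{lemm}\label{lem:vertices}
If $D$ is large, we have $|V|\gg D^{n/2}(\lambda^n)$.
\end{lemm}

\begin{proof}
Let $z_0$ be the standard positive plane in $\R^{2,n}$. Choose an orthogonal basis of $z_0^\perp$ made of vectors of square $-\frac23\eps$. Let $B$ be a product of balls centered at these vectors, so small that every $(x_1,\dots,x_n)\in B$ has the following two properties:
\begin{equation}\label{gram}
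\frac\eps2\sum_ia_i^2<-\Bigl(\sum_ia_ix_i\Bigr)^2<\eps\sum_ia_i^2\qquad\textnormal{for all nonzero }a\in\R^n,
\end{equation}
and the positive plane orthogonal to $x_1,\dots,x_n$ lies in $B_{z_0}$.

Complete $v$ to a basis $(v,v_2,\dots,v_r)$ of $\Lambda^\vee$. The lattice $\Lambda'\coloneqq\Z v+N\Lambda^\vee$ has index $N^{r-1}$ in $\Lambda^\vee$, and it has the basis $(v,v+Nv_2,\dots,v+Nv_r)$, whose elements all lie in $v+N\Lambda^\vee$.

Let $z$ be a point as in Lemma~\ref{lem:thick}, identify $(\Lambda_\R,z)$ isometrically with $(\R^{2,n},z_0)$, and set $T\coloneqq D^{1/(2r)}$. The Euclidean lattice $T^{-1}\Lambda$ has covolume $1$ and minimum $\gg1$. By Mahler's criterion, it lies in a fixed compact set of lattices. The same is then true of $T\Lambda^\vee$, and of $T\Lambda'$. Thus $T\Lambda'=\gamma\Z^r$, with $\gamma$ in a compact set that depends only on $n,\kappa,N$. Apply Lemma~\ref{lem:sieve}, taking for $a$ the first $n$ vectors of the basis above. We obtain $\gg T^{rn}=D^{n/2}$ tuples $(x_1,\dots,x_n)\in B$ that are primitive in $\Lambda'$ and whose entries lie in $v+N\Lambda^\vee$. By \eqref{gram}, these entries are in $\cA_v$.

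Given such a tuple, let $z'\in B_z$ be the point orthogonal to it. Any $x\in\cA_v$ orthogonal to $z'$ lies in $\Lambda'\cap\bigoplus\R x_i=\bigoplus\Z x_i$. Since $-x^2<\eps$, the first inequality in \eqref{gram} forces $x=\pm x_i$ for some $i$. The sign is $+$, because $2v\notin N\Lambda^\vee$. Therefore $z'$ is a vertex, and it determines the tuple up to order.

We have shown that $B_z$ contains $\gg D^{n/2}$ vertices, for all $z$ above half of $X$. It remains to apply \eqref{fubini} to the counting measure of the set of vertices.
\end{proof}

\subsection{Modular forms of negative weight}

\begin{proof}[Proof of Proposition~\ref{prop:big}]
Assume that $D$ is large, so that $V\ne\varnothing$. Choose $k>r$ such that $\lambda^{k}$ is a very ample line bundle, and a section $F$ of $\lambda^k$ that vanishes at no point of $V$. For $1\le j\le n$, consider the series
\[
P_j(z)\coloneqq\sum_{x\in\cA_v}(x,z)^{-jk}
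\]
on the cone over $\Omega$. We have $4|(x,z)|^2=(z,\bar z)(\|x\|_z^2+x^2)$, and $x^2$ is bounded on $\cA_v$. Since $k>r$, the series converges normally on any compact set once finitely many terms are removed. It defines a rational section of $\lambda^{jk}$ whose polar divisor is at most $jkW_v$. Set $K\coloneqq n!\,k$ and
\[
Q_0\coloneqq F^{n!},\qquad Q_j\coloneqq P_j^{n!/j}\quad(1\le j\le n).
\]
These are sections of $\cO_{\oX}(K\lambda+KW_v)$. They define a rational map $\phi\colon\oX\dashrightarrow\P^n$. We claim that $\phi$ is dominant and that
\begin{equation}\label{deg}
\deg(\phi)\ge K^n|V|.
\end{equation}

The polynomials $q_j(w)\coloneqq(w_1^{jk}+\dots+w_n^{jk})^{n!/j}$, for $1\le j\le n$, are homogeneous of degree $K$. By Newton's identities, their only common zero is the origin. They therefore define a finite map $q\colon\C^n\to\C^n$ of degree $K^n$. Fix a general $a\in\C^n$. Its fiber consists of $K^n$ points of $(\C^*)^n$, at which $q$ is \'etale.

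Consider a vertex, with associated vectors $x_1,\dots,x_n$. Choose a local holomorphic section of the cone over $\Omega$ on which $F=1$. The functions $t_i\coloneqq(x_i,z)$ are then local coordinates centered at the vertex, and $P_j-\sum_it_i^{-jk}$ is holomorphic. After the substitution $t_i=1/(Rw_i)$, the function $R^{-K}Q_j$ converges to $q_j$ as $R\to+\infty$, uniformly on compact subsets of $(\C^*)^n$. For $R$ large, there are thus $K^n$ points close to the vertex at which $\phi$ is a local isomorphism and takes the value $(1:R^Ka_1:\dots:R^Ka_n)$. The same $R$ can be used for all points of the finite set $V$, and this proves the claim.

Let $\pi\colon Y\to\oX$ be a projective resolution such that $\phi\circ\pi$ is a morphism. Consider the nef $\Q$-divisors $H\coloneqq\pi^*\lambda$ and $L\coloneqq\frac1K(\phi\circ\pi)^*\cO(1)$. By construction,
\begin{equation}\label{push}
\lambda+W_v\sim_\Q\pi_*L+E,\qquad\textnormal{with $E$ effective.}
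\end{equation}
Set $s_j\coloneqq(L^j\cdot H^{n-j})$, so that $s_0=(\lambda^n)$. We have
\[
\begin{aligned}
s_1&\ll D^{1/2}s_0&&\textnormal{(by \eqref{push} and Lemma~\ref{lem:degree}),}\\
s_n&\ge|V|\gg D^{n/2}s_0\qquad&&\textnormal{(by \eqref{deg} and Lemma~\ref{lem:vertices}).}
\end{aligned}
\]
By the Khovanskii--Teissier inequalities (\cite[Section~1.6]{laz}), the $s_j$ are positive and satisfy $s_j^2\ge s_{j-1}s_{j+1}$. Therefore,
\[
s_{n-1}\le s_0(s_1/s_0)^{n-1}\ll D^{(n-1)/2}s_0,
\]
and $s_n>2ns_{n-1}$ when $D$ is large.

Siu's criterion (\cite[Theorem~2.2.15]{laz}) states that the difference $L-L'$ of two nef $\Q$-divisors is big if $(L^n)>n(L^{n-1}\cdot L')$. Hence $L-2H$ is big. Pushing forward and using \eqref{push}, we see that a positive multiple of $W_v-\lambda$ is linearly equivalent to an effective divisor. This is the statement of the proposition.
\end{proof}

\section{Complete subvarieties that avoid the discriminant}\label{sec:avoid}

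In this section, we reduce the construction of complete subvarieties to a question about quadratic forms modulo $N$, and we prove Theorem~\ref{main}.

\begin{theo}\label{thm:lattice}
Fix positive integers $n\ge4$, $\kappa$, $m$, and $N\ge3$. Let $\Lambda$ be a $\kappa$-cyclic even lattice of signature $(2,n)$ with $|\Lambda^\vee/\Lambda|\ge D_0(n,\kappa,N,1/m)$. Let $\Gamma_0\subset O^+(\Lambda)$ be a subgroup of finite index, let $\cR$ be a $\Gamma_0$-stable set of vectors $\delta\in\Lambda$ with $-m\le\delta^2<0$, and set
\[
X^0\coloneqq\Gamma_0\backslash\Bigl(\Omega\smallsetminus\bigcup_{\delta\in\cR}\Omega_\delta\Bigr).
\]
Let $\Pi\subset\Lambda/N\Lambda$ be a free direct summand of rank $t$ that contains the class of no element of $\cR$.
\begin{itemize}
\item[\textnormal{(a)}] If $t\ge5$, then $X^0$ has property $(C_{t-4})$.
\item[\textnormal{(b)}] If $t\ge3$ and $\Pi$ contains the class of no primitive isotropic vector of $\Lambda$, then $X^0$ has property $(C_{t-2})$.
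\end{itemize}
\end{theo}

\subsection{Moving an intersection of big divisors}

\begin{lemm}\label{lem:move}
Let $\oX$ be an irreducible projective variety of dimension $n$, let $A$ be an ample line bundle, and let $B,W_1,\dots,W_g$ be proper closed subsets. Assume that $A^{-1}$ has a nonzero section $\Psi_i$ on $\oX\smallsetminus W_i$, for each $i$. Assume also that
\[
B_0\coloneqq B\cap W_1\cap\dots\cap W_g
\]
has dimension at most $s$, where $s=-1$ is allowed if $B_0$ is empty. If $d\coloneqq n-g-s-1$ is positive, then $\oX\smallsetminus B$ has property $(C_d)$.
\end{lemm}

\begin{proof}
Let $\cU$ be the set of smooth points of $\oX\smallsetminus(B\cup W_1\cup\dots\cup W_g)$ at which no $\Psi_i$ vanishes, and let $\Sigma\subset\cU$ be finite. Choose $M$ so large that $H^0(\cI_B\otimes A^M)$ surjects onto $H^0(A^M|_\Sigma)$, that $\cI_\Sigma\otimes A^M$ is globally generated, and that $H^0(\cI_{B\cup\Sigma}\otimes A^M)$ embeds $\cU\smallsetminus\Sigma$ in a projective space.

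For each $i$, consider the vector space of pairs $(c,F)\in\C\oplus H^0(\cI_B\otimes A^M)$ such that the function $c-\Psi_i^MF$ vanishes on $\Sigma$. It contains all pairs $(0,F)$ with $F$ vanishing on $\Sigma$, so it defines a very ample linear system on $\cU\smallsetminus\Sigma$. It also contains a pair with $c\ne0$. Choose successively general members
\[
u_i=c_i-\Psi_i^MF_i\qquad(1\le i\le g),
\]
so that $c_i\ne0$, and then $s+1$ general sections $G_0,\dots,G_s$ of $\cI_\Sigma\otimes A^M$. The $G_j$ have no common zero on $B_0$.

By Bertini's theorem, the common zero locus of the $u_i$ and the $G_j$ in $\cU\smallsetminus\Sigma$ is irreducible of dimension $d$. Let $Z$ be its closure in $\oX$. The common zero locus in $\cU$ contains $\Sigma$ and has dimension at least $d\ge1$ at each of its points, hence $\Sigma\subset Z$.

Suppose that $Z$ contains a point $y\in B$. If $y\notin W_i$, the function $u_i$ is regular at $y$ and $u_i(y)=c_i\ne0$. This is impossible, because $u_i$ vanishes on a dense subset of $Z$. Therefore $y\in B_0$, which is also impossible, because all the $G_j$ vanish on $Z$. Thus $Z\subset\oX\smallsetminus B$.
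\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Choose a neat subgroup $\Gamma\subset\Gamma_0$ of finite index that acts trivially on $\Lambda^\vee/N\Lambda^\vee$, and use the notation of Section~\ref{sec:big} with $\eps\coloneqq1/m$. The set $\cR$ is a finite union of $\Gamma$-orbits, so the image $\Delta\subset X$ of $\bigcup_{\delta\in\cR}\Omega_\delta$ is algebraic. The map $X\smallsetminus\Delta\to X^0$ is finite and surjective. It is therefore enough to treat $\oX\smallsetminus B$, where $B\coloneqq\Delta\cup\partial X$.

Set $g\coloneqq n+2-t$. Since $\SL_r(\Z)\to\SL_r(\Z/N\Z)$ is surjective, there are primitive vectors $v_1,\dots,v_g\in\Lambda^\vee$ such that
\[
\Pi=\{u\in\Lambda/N\Lambda\mid(v_1,u)=\dots=(v_g,u)=0\}.
\]
Set $W_i\coloneqq W_{v_i}$. We will use the following observation twice: if $u\in\Lambda$ is orthogonal to some $x_i\in\cA_{v_i}$ for every $i$, the class of $u$ lies in $\Pi$.

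We first show that
\begin{equation}\label{empty}
\Delta\cap W_1\cap\dots\cap W_g=\varnothing.
\end{equation}
Otherwise, some $z\in\Omega$ is orthogonal to a vector $\delta\in\cR$ and to vectors $x_i\in\cA_{v_i}$, for $1\le i\le g$. They all lie in the orthogonal complement of the plane $z$, which is negative definite, so that
\[
(x_i,\delta)^2\le x_i^2\,\delta^2<\eps m=1.
\]
As $(x_i,\delta)$ is an integer, it vanishes. The class of $\delta$ then lies in $\Pi$, contrary to our assumption. This proves \eqref{empty}.

The set $B_0\coloneqq B\cap W_1\cap\dots\cap W_g$ is thus contained in $\partial X$ and has dimension at most $1$. In case (b), we claim that it is empty. Each component of $W_i$ is the image of the Baily--Borel compactification of an arithmetic quotient of some $\Omega_x$, with $x\in\cA_{v_i}$. The boundary stratum attached to an isotropic subspace of $x^\perp$ maps to the stratum of $\partial X$ attached to the same subspace. Suppose that $B_0$ meets the stratum attached to $J\subset\Lambda_\Q$. Since $\cA_{v_i}$ is $\Gamma$-stable, $J$ is orthogonal to some $x_i\in\cA_{v_i}$ for every $i$. The class of a primitive vector of $J\cap\Lambda$ then lies in $\Pi$, which is excluded.

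Proposition~\ref{prop:big} provides sections $\Psi_1,\dots,\Psi_g$ as in Lemma~\ref{lem:move}; after taking powers, we may assume that they have the same weight. The lemma applies with $s=1$ in case (a) and with $s=-1$ in case (b). Since $n-g=t-2$, this proves the theorem.
\end{proof}

\subsection{The case of K3 surfaces}

Let $U$ be the hyperbolic plane and set
\[
\Lambda_1\coloneqq U^{\oplus2}\oplus E_8(-1)^{\oplus2},\qquad\Lambda\coloneqq\Lambda_1\oplus\Z w,\qquad\textnormal{with }w^2=-2e.
\]
By the Torelli theorem and the surjectivity of the period map (\cite[Chapter~6]{huy2}), $\cF^0_{2e}$ is the variety $X^0$ of Theorem~\ref{thm:lattice}, where $\Gamma_0$ is the subgroup of $O^+(\Lambda)$ that acts trivially on $\Lambda^\vee/\Lambda$ and $\cR$ is the set of vectors of square $-2$. The group $\Lambda^\vee/\Lambda$ is cyclic of order $2e$, so we can take $n=19$, $\kappa=1$, and $m=2$.

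\begin{proof}[Proof of Theorem~\ref{main}]
For every prime $p$, the lattice $\Lambda_1\otimes\Z_p$ is even and unimodular, of rank $20$ and determinant $1$, hence isomorphic to $U^{\oplus10}\otimes\Z_p$. For every $N\ge2$, there is therefore a free direct summand $I\subset\Lambda_1/2N\Lambda_1$ of rank $10$ on which the form vanishes modulo $2N$.

For (a), take $N=2$ and $\Pi\coloneqq I$. A vector whose class modulo $4$ is in $\Pi$ has square divisible by $4$, so it is not in $\cR$. Theorem~\ref{thm:lattice}(a) applies with $t=10$.

For (b), let $\Pi\subset\Lambda/2N\Lambda$ be spanned by $I$ and $w$. If the class of $\delta$ is in $\Pi$, then $\delta^2\equiv-2ea^2\pmod{2N}$ for some integer $a$. The equality $\delta^2=-2$ would give $ea^2\equiv1\pmod N$, and $e$ would be the square of a unit modulo $N$. Theorem~\ref{thm:lattice}(a) therefore applies with $t=11$.

The only square of a unit modulo $24$ is $1$. Finally, if $N$ is a product of $j$ distinct odd primes, the squares of units have density less than $2^{-j}$. The set of $e$ for which $(C_7)$ fails thus has upper density at most $2^{-j}$, for every $j$.
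\end{proof}

\begin{rema}\label{rem}
Some points of $\cF^0_{2e}$ lie on no complete surface. For $e\ge2$, the image of $\Omega_w$ defines a nonempty divisor in $\cF^0_{2e}$, the unigonal divisor. The quasi-pullback of the Borcherds form from $\Lambda_1\oplus E_8(-1)$ (see \cite[Theorem~1.2]{bkps}) is a modular form of positive weight on $\Omega_w$ that vanishes only along hyperplanes $\Omega_\delta$ with $\delta^2=-2$. So the unigonal divisor contains no complete curve. Since it is $\Q$-Cartier, any irreducible complete subvariety of $\cF^0_{2e}$ that meets it has dimension at most $1$.
\end{rema}

\section{Complete families of hyper-K\"ahler manifolds}\label{sec:HK}

We recall in Section~\ref{subsec:periods} why moduli spaces of polarized hyper-K\"ahler manifolds are of the form considered in Theorem~\ref{thm:lattice}. It then remains to find the summand $\Pi$. We do this for an arbitrary deformation type in Section~\ref{subsec:general} and for the generalized Kummer type in Section~\ref{subsec:Kum}.

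\subsection{Periods}\label{subsec:periods}

Fix a deformation type with second Betti number $b\ge7$. Let $\Lambda_0$ be its Beauville--Bogomolov--Fujiki lattice, with the form multiplied by $2$ if it is odd. Let $\cM$ be as in the introduction, let $h\in\Lambda_0$ be the class of the polarization for some marking, and set $\Lambda\coloneqq h^\perp$. This lattice has signature $(2,b-3)$ and rank $r=b-1$. We use the following results.

\begin{itemize}
\item The period map is an open embedding of $\cM$ into $\Gamma_0\backslash\Omega$, where $\Gamma_0\subset O^+(\Lambda)$ is the polarized monodromy group, which has finite index (\cite{ver}, \cite[Theorem~8.4]{mar}).
\item Its image is the variety $X^0$ attached to the set $\cR$ of primitive MBM classes (also called wall divisors) orthogonal to $h$. Indeed, the marked period map is surjective on each connected component (\cite[Theorem~8.1]{huy1}). The MBM classes of type $(1,1)$ cut the positive cone into chambers, which are the K\"ahler cones of the marked manifolds in that component with the given period (\cite{av1}, \cite[Theorem~5.16]{mar}).
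\item There is an integer $m$, depending only on the deformation type, such that every primitive MBM class $\delta$ satisfies $-m\le\delta^2<0$ (\cite[Corollary~1.4]{av2}).
\end{itemize}

Set $\kappa\coloneqq|\det\Lambda_0|$. The restriction map $\Lambda_0^\vee\to\Lambda^\vee$ is surjective, so $\Lambda^\vee/\Lambda$ is a quotient of $\Lambda_0^\vee/\Lambda$. The latter group contains $\Lambda_0/\Lambda\simeq\Z$ with index $\kappa$, hence $\Lambda$ is $\kappa$-cyclic. Moreover,
\begin{equation}\label{det}
\det\Lambda=\frac{h^2\det\Lambda_0}{\operatorname{div}(h)^2},
\end{equation}
where $\operatorname{div}(h)$, the positive generator of the ideal $(h,\Lambda_0)$, divides $\kappa$. Thus $|\Lambda^\vee/\Lambda|\ge h^2/\kappa$. For fixed $N$, the lower bound required in Theorem~\ref{thm:lattice} therefore holds in all large degrees, for all components $\cM$.

\subsection{Arbitrary deformation types}\label{subsec:general}

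\begin{lemm}\label{lem:modp}
Let $p$ be an odd prime. Any quadratic space of dimension $r$ over $\mathbf F_p$, possibly degenerate, has a subspace of dimension $\lfloor r/2\rfloor$ on which the form represents no nonzero square. If $r$ is odd and $(-1)^{(r-1)/2}$ times the determinant is not a square, there is such a subspace of dimension $(r+1)/2$.
\end{lemm}

\begin{proof}
The radical can always be added to the subspace, so we may assume that the form is nondegenerate. If $r=2j+1$, the space is $U^{\oplus j}\oplus\langle a\rangle$, where $a$ is $(-1)^j$ times the determinant. Take a maximal isotropic subspace of $U^{\oplus j}$, and add the last line if $a$ is not a square. If $r=2j>0$, the space is the sum of $U^{\oplus(j-1)}$ and of a nondegenerate plane, which represents all nonzero elements of $\mathbf F_p$. Take a maximal isotropic subspace of $U^{\oplus(j-1)}$ and add a vector of the plane at which the value of the form is not a square.
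\end{proof}

For an odd prime $\ell$, let $P_\ell$ be the unimodular $\Z_\ell$-lattice of rank $2$ that is anisotropic modulo $\ell$. In each of the two lattices
\begin{equation}\label{aniso}
P_\ell\oplus\langle2\ell\rangle\qquad\textnormal{and}\qquad P_\ell\oplus P_\ell(\ell),
\end{equation}
the square of a primitive vector is never divisible by $\ell^2$. Any even lattice of rank $j$ embeds primitively in $U^{\oplus j}$, so these two lattices embed primitively in $P_\ell\oplus U$ and in $P_\ell\oplus U^{\oplus2}$ respectively.

\begin{proof}[Proof of Theorem~\ref{thm:HK}]
Fix a prime $p\equiv1\pmod{8\cdot m!}$ that does not divide $\kappa$. By quadratic reciprocity, $-1,\dots,-m$ are nonzero squares modulo $p$. Lemma~\ref{lem:modp} therefore gives a subspace $\Pi_p\subset\Lambda/p\Lambda$ of dimension $\lfloor(b-1)/2\rfloor$ that contains the class of no element of $\cR$. If $b\ge11$, Theorem~\ref{thm:lattice}(a), with $N=p$, proves the first statement.

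If $7\le b\le10$, fix an odd prime $\ell$ that does not divide $p\kappa$. The $\ell$-part of $\Lambda^\vee/\Lambda$ is cyclic, so $\Lambda\otimes\Z_\ell$ has a unimodular orthogonal summand of rank at least $r-1\ge5$. Unimodular $\Z_\ell$-lattices are classified by rank and determinant, so this summand splits off $P_\ell\oplus U$. Hence $\Lambda\otimes\Z_\ell$ contains the first lattice in \eqref{aniso} as a primitive sublattice. Take $N\coloneqq p\ell^2$. Let $\Pi$ be the summand of rank $3$ given modulo $\ell^2$ by this sublattice, and modulo $p$ by a $3$-dimensional subspace of $\Pi_p$. Theorem~\ref{thm:lattice}(b) gives property $(C_1)$.

Assume finally that $b\ge10$ is even. If $h^2\det\Lambda_0$ is not a square modulo $p$, then \eqref{det} and Lemma~\ref{lem:modp} allow us to take $\Pi_p$ of dimension $b/2$. We get property $(C_{b/2-4})$ as soon as $h^2$ is large in terms of $p$. The condition holds for $(p-1)/2$ classes of $h^2$ modulo $p$. Using $j$ such primes, we see that the exceptional degrees have upper density at most $(2/3)^j$. By Dirichlet's theorem, $j$ can be taken arbitrarily large.
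\end{proof}

\subsection{The generalized Kummer type}\label{subsec:Kum}

Here $\Lambda_0=U^{\oplus3}\oplus\langle-2k-2\rangle$ is the orthogonal complement in $U^{\oplus4}$ of a primitive vector $\mathbf v$ of square $2k+2$, and $\cM$ has dimension $4$. Every MBM class is proportional to the orthogonal projection to $\Lambda_0\otimes\Q$ of a vector $\mathbf a\in U^{\oplus4}$ such that $0<(\mathbf a,\mathbf v)<\mathbf v^2$. This follows from the description of the walls in \cite{yos} and \cite{mon} (see also \cite{klm} and \cite[Section~4.3]{dm}).

\begin{proof}[Proof of Theorem~\ref{thm:Kum}]
The projection of such a vector $\mathbf a$ lies in $\Lambda_0^\vee$ but not in $\Lambda_0$. Every $\delta\in\cR$ therefore lies in $p\Lambda_0^\vee$ for some prime $p$. Its class in $\Lambda_0/p\Lambda_0$ is then a nonzero element of the radical of the bilinear form. This implies that $p$ divides $2k+2$, and that the radical is a line. For each prime $p$ dividing $2k+2$, choose a $4$-dimensional subspace $\Pi_p$ of $\Lambda/p\Lambda\subset\Lambda_0/p\Lambda_0$ that does not contain this line.

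Let $\ell$ be an odd prime modulo which $-(2k+2)h^2$ is not a square. By \eqref{det}, the lattice $\Lambda\otimes\Z_\ell$ is unimodular of rank $6$ and is not isomorphic to $U^{\oplus3}$. It is therefore isomorphic to $P_\ell\oplus U^{\oplus2}$, and it contains the second lattice in \eqref{aniso} as a primitive sublattice. Together with the $\Pi_p$, this sublattice defines a free summand $\Pi$ of rank $4$ modulo $N\coloneqq\ell^2\prod_{p\mid2k+2}p$. By Theorem~\ref{thm:lattice}(b), $\cM$ has property $(C_2)$ when $h^2$ is large in terms of $\ell$. As in the previous proof, letting $\ell$ vary shows that the exceptional degrees have density zero.

For the upper bound, we intersect with Hecke translates of a product, as is done for abelian varieties in \cite{gmst}. The hyperplane $h^\perp$ meets a $3$-dimensional isotropic subspace of $\Lambda_0\otimes\Q$ in dimension at least $2$, so $\Lambda_\Q$ contains $U^{\oplus2}\otimes\Q$. In particular, $X$ is not complete. Let $\Omega'\subset\Omega$ be the period domain of $U^{\oplus2}\otimes\Q$. For each rational element $\gamma$ of the identity component $G$ of $O(\Lambda_\R)$, the image of $\gamma\Omega'$ in $X$ is the image of a finite morphism from a product of two affine modular curves. It therefore contains no complete curve.

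If $\cM$ contains a complete threefold, so does $X$. Let $\widetilde Z\subset\Omega$ be the preimage of such a threefold and let $z$ be a smooth point of $\widetilde Z$. The stabilizer of $z$ in $G$ acts irreducibly on $T_z\Omega$, so there is $\gamma\in G$ such that $\gamma\Omega'$ meets the hypersurface $\widetilde Z$ transversely at $z$. The intersection remains nonempty when $\gamma$ is slightly perturbed, and rational elements are dense in $G$. For a rational $\gamma$, we thus obtain a complete curve in the image of $\gamma\Omega'$, which is a contradiction.
\end{proof}

\end{document}
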